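\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\En}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ex}{\mathbb E}

\begin{document}
\title{The Einstein relation and sub-Gaussian heat kernel estimates on random planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Einstein relation and two-sided sub-Gaussian heat kernel estimates on random planar maps, simultaneously at all vertices and scales of a large ball. For uniform quadrangulations, finite or infinite, and for uniform finite maps, the error factor is a power of a logarithm. For mated-CRT maps of every parameter $\gamma\in(0,2)$, the uniform infinite triangulation and three decorated models, it is subpolynomial. We derive the estimates from volume and resistance bounds alone, with polynomial dependence on the constants. We also construct a coupling under which a uniform quadrangulation is roughly isometric to the Brownian sphere with polylogarithmic distortion.
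\end{abstract}

\section{Introduction}

Einstein's theory of Brownian motion ties the rate at which a particle spreads to the resistance offered by the medium. On a graph this rate is measured by the mean time $E(x,R)$ in which the random walk leaves the ball $B(x,R)$. For fractals the connection is usually written as an identity between exponents \cite{AO}. Telcs \cite{T} proved the more informative form
\begin{equation}\label{er}
E(x,2R)\simeq\rho(x,R,2R)\,v(x,R,2R)\qquad\text{for all }x\text{ and }R,
\end{equation}
where $\rho$ and $v$ are the resistance and the volume of the annulus. He assumed controlled weights and volume doubling, together with time comparison or with conditions that include the elliptic Harnack inequality. The uniformity in $x$ and $R$ is what makes \eqref{er} a step towards heat kernel estimates. For graphs of uniform geometry such estimates are now well understood (cf.\ \cite{GT}, \cite{BB}, \cite{BCK}, \cite{EB}).

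Random planar maps are among the most studied sub-diffusive graphs, and they lie outside this theory. Their degrees are unbounded and irregular patches occur at every scale. The methods that tolerate volume fluctuations \cite{Cr1} need a resistance which grows like a power, and here it does not.

Our aim is to carry out the whole programme on these maps. Let $\Gamma$ be one of the infinite maps listed in Section \ref{smaps}, with root $o$ and volume exponent $\alpha$, and put
\[
\Phi(d,t)=(d^\alpha/t)^{1/(\alpha-1)} .
\]
We show in Theorems \ref{tquad} and \ref{tgamma} that almost surely, for all large $N$, all $x,y\in B(o,N)$, and all $R^\alpha\le N$ and $t\le N$,
\begin{gather*}
L^{-1}\le\frac{E(x,2R)}{\rho(x,R,2R)v(x,R,2R)}\le L,\qquad L^{-1}\le\rho(x,R,2R)\le L,\\
p_t(x,y)\le\frac Lt\,e^{-\Phi(d,t)/L},\qquad
p_t(x,y)+p_{t+1}(x,y)\ge\frac1t\,e^{-L(1+\Phi(d,t))}.
\end{gather*}
Here $d=d(x,y)$, and $t\ge d$ in the last inequality. For the uniform infinite planar quadrangulation (UIPQ), $\alpha=4$ and $L$ is a power of $\log N$. For the other maps $L=N^\zeta$ with any $\zeta>0$. The polylogarithmic result also holds at all vertices of a large uniform quadrangulation or uniform planar map.

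Earlier results on these walks in the graph metric concern the walk started at the root. Gwynne and Miller \cite{GM1} and Gwynne and Hutchcroft \cite{GH} found the spectral dimension and the displacement exponent of maps that have a mating-of-trees encoding. Lee \cite{Lee} proved the Einstein relation between exponents on unimodular networks, and listed the UIPQ as an open case; sub-diffusivity there is due to Benjamini and Curien \cite{BC}. Scaling limits of the walk are known for some models (\cite{BG}, \cite{Ho}, \cite{OAI}). Murugan \cite{Mu} obtained sub-Gaussian estimates on planar graphs whose circle packing is quasisymmetric. For Liouville Brownian motion, the exponent of the off-diagonal decay between fixed points is found in \cite{DZZ}. Andres, Kajino, Kavvadias and Miller \cite{AKKM} proved two-sided bounds for that process when $\gamma=\sqrt{8/3}$, and we use their volume and exit time estimates. To our knowledge, neither the uniform relation nor two-sided off-diagonal bounds were known on any of the maps considered here.

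Section \ref{sdef} collects the definitions. In Section \ref{sineq} we deduce all the estimates from three conditions on volume and resistance. The constants in these conditions must grow with $N$, so we avoid the Harnack inequality and keep every loss polynomial. Section \ref{smodel} verifies the conditions for a graph that resembles a conformal surface. Section \ref{squad} couples quadrangulations with the Brownian sphere, and Section \ref{sgamma} treats the other universality classes. Comparing a map with a continuum model by strong approximation is an idea of Gwynne, Holden and Sun \cite{GHS}, who applied it to maps encoded by a walk with independent steps. Section \ref{squad} develops it for labelled trees.

\section{Basic definitions}\label{sdef}

Let $\Gamma$ be a connected, locally finite graph, possibly with loops and multiple edges. Let $\mu(x)$ be the degree of $x$, and let $X_t$ be the simple random walk, with transition operator $P$. The heat kernel is $p_t(x,y)=\Prob_x(X_t=y)/\mu(y)$. For the graph distance $d$ put
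\begin{gather*}
B(x,R)=\{y:d(x,y)<R\},\qquad V(x,R)=\mu(B(x,R)),\\
v(x,r,R)=V(x,R)-V(x,r).
\end{gather*}
We write $a\lesssim b$ if $a\le b$ up to an error factor that is specified in each section, and $a\approx b$ if $a\lesssim b\lesssim a$. ``With high probability'' means with probability tending to one.

\subsection{The mean exit time and the resistance}

Let $T_{x,R}$ be the exit time from $B(x,R)$, and let $E(x,R)=\Ex_xT_{x,R}$. The energy is
\[
\En(f,h)=\sum_{\text{edges }xy}(f(x)-f(y))(h(x)-h(y))=((I-P)f,h)_\mu .
\]
We put $\En(f)=\En(f,f)$, and $\En_A$ is the sum over the edges with both ends in $A$. The resistance of an annulus is given by
\[
\rho(x,r,R)^{-1}=\min\{\En(\varphi):\varphi=1\text{ on }B(x,r),\ \varphi=0\text{ off }B(x,R)\}.
\]
Let $g=g^B(x,\cdot)$ be the Green kernel of the walk killed on leaving a finite set $B\ne\Gamma$. It is largest at $x$, the mean exit time from $B$ is $\sum_yg(y)\mu(y)$, and $\En(g,f)=f(x)$ whenever $f$ vanishes off $B$.

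\subsection{The conditions and the estimates}

Fix $\alpha\ge2$ and let $L\ge2$.

\begin{definition}\label{dgood}
A pair $(x,r)$ with $r\ge1$ is \emph{$L$-good} if
\begin{gather}
L^{-1}r^\alpha\le V(x,r)\le Lr^\alpha,\tag{$V$}\\
\rho(x,r,Lr)\ge L^{-1},\tag{$\rho_\ge$}\\
(f(x)-f(y))^2\le L\,\En_{B(x,Lr)}(f)\quad\text{for all $f$ and all }y\in B(x,r).\tag{$\rho_\le$}
\end{gather}
A rooted graph $(\Gamma,o)$ satisfies $(G_{R,L})$ if $(x,r)$ is $L$-good for all $x\in B(o,R)$ and $1\le r\le R$.
\end{definition}

Condition $(\rho_\le)$ bounds the effective resistance between $x$ and $y$ inside $B(x,Lr)$. If $L\le R-1$, then $(G_{R,L})$ depends only on the edges incident to $B(o,R^2)$.

\begin{definition}\label{dest}
Let $W\subset\Gamma$. We say that \emph{the estimates hold on $(W,N)$ with constant $L$} if the following is true for all $x,y\in W$, with $d=d(x,y)$, and all integers $R,t\ge1$ such that $R^\alpha\le N$ and $t\le N$.
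\begin{itemize}
\item[$(ER)$] With $\rho=\rho(x,R,2R)$ and $v=v(x,R,2R)$, each of
\[
\frac{E(x,2R)}{\rho v},\qquad\rho,\qquad\frac v{R^\alpha},\qquad\frac{V(x,R)}{R^\alpha},\qquad\frac{E(x,R)}{R^\alpha}
\]
lies in $[L^{-1},L]$.
\item[$(DE)$] $(Lt)^{-1}\le p_{2t}(x,x)\le L/t$.
\item[$(UE)$] $p_t(x,y)\le Lt^{-1}\exp(-\Phi(d,t)/L)$.
\item[$(LE)$] $p_t(x,y)+p_{t+1}(x,y)\ge t^{-1}\exp(-L(1+\Phi(d,t)))$ if $t\ge d$.
\end{itemize}
\end{definition}

\subsection{The maps}\label{smaps}

Let $Q_n$ be a uniform rooted planar quadrangulation with $n$ faces, and $M_n$ a uniform rooted planar map with $n$ edges. The UIPQ is the local limit of $Q_n$. For these maps $\alpha=4$.

The other maps are the mated-CRT map with parameter $\gamma\in(0,2)$, defined in Section \ref{sgamma}, and the following infinite maps of \cite{GHS}:
\begin{itemize}
\item the uniform infinite planar triangulation of type II ($\gamma=\sqrt{8/3}$);
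\item the spanning-tree-weighted map ($\gamma=\sqrt2$);
\item the uniform bipolar-oriented map ($\gamma=\sqrt{4/3}$);
\item the Schnyder-wood-decorated triangulation ($\gamma=1$).
\end{itemize}
For them $\alpha=d_\gamma>2$ is the Hausdorff dimension of the $\gamma$-Liouville quantum gravity (LQG) metric of \cite{GM2}.

\section{Basic inequalities}\label{sineq}

This section is deterministic and does not use planarity. Here $a\lesssim b$ means $a\le L^Cb$, with $C$ depending only on $\alpha$.

\begin{theorem}\label{tdet}
There is $C_0=C_0(\alpha)$ with the following property. If $(z,r)$ is $L$-good whenever $d(z,W)\le L^{C_0}N$ and $1\le r\le L^{C_0}N^{1/\alpha}$, then the estimates hold on $(W,N)$ with constant $L^{C_0}$.
\end{theorem}

We prove the theorem in a series of lemmas. They use only radii $\lesssim N^{1/\alpha}$ and centres at distance $\lesssim N$ from $W$, so every pair that occurs is good once $C_0$ is large. By $(V)$ we have $V(x,2Lr)>V(x,r)$. Hence there are vertices at every distance needed below, even if $\Gamma$ is finite.

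\begin{lemma}\label{lnarrow}
There is $K$, with $L\le K\lesssim1$, such that $\rho(x,r,2r)\ge1/K$ and
\begin{equation}\label{res}
(f(x)-f(y))^2\le K\,\En_{B(x,2r)}(f)\qquad\text{for }y\in B(x,r).
\end{equation}
\end{lemma}

\begin{proof}
If $r\le4L$, use the indicator of $B(x,r)$ for the first claim, and the Cauchy--Schwarz inequality along a geodesic for the second.

Otherwise let $s=r/L$. By $(V)$, a maximal $s$-separated subset $\{z_i\}$ of $B(x,r)$ has $\lesssim1$ points. Take the maximum of the minimizers for $\rho(z_i,s,Ls)$. It equals $1$ on $B(x,r)$, vanishes off $B(x,2r)$, and has energy $\lesssim1$. For \eqref{res}, cut a geodesic from $x$ to $y$ into $\lesssim1$ pieces of length less than $s$, and apply $(\rho_\le)$ to each piece.
\end{proof}

\begin{lemma}\label{lexit}
For integers $r\ge1$ we have $\max_y\Ex_yT_{x,r}\lesssim r^\alpha\lesssim E(x,r)$.
\end{lemma}

\begin{proof}
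Let $y\in B(x,r)$ and $g=g^{B(x,r)}(y,\cdot)$. The function $g$ vanishes at distance $r$ from $x$. So \eqref{res} with radius $2r$ gives $g(y)^2\lesssim\En(g)=g(y)$. Thus $g\lesssim1$, and the upper bound follows from $(V)$.

For the lower bound let $g=g^{B(x,2r)}(x,\cdot)$. For every $s>0$,
\[
\En(g\wedge s)\le\En(g,g\wedge s)\le s .
\]
Take $s=\max\{g(z):d(x,z)\ge r-1\}$, and let $\varphi$ be the minimizer for $\rho(x,r,2r)$. We have $g=g\wedge s$ at both ends of every edge on which $\varphi$ varies. Hence
\[
1=\En(g,\varphi)=\En(g\wedge s,\varphi)\le\sqrt{sK},
\]
so $s\ge1/K$. By the maximum principle, the set $\{g\ge1/K\}$ is connected and contains $x$. It therefore has a vertex at each distance at most $r-1$ from $x$.

Let $J=\lceil4K^2\rceil$ and $a=\lfloor r/(4J)\rfloor$. We may assume $a\ge1$, because exit times are at least one. Choose vertices $z_j\in\{g\ge1/K\}$ with $d(x,z_j)=4aj$ for $0\le j<J$. The balls $B(z_j,2a)$ are disjoint, and $h=g\wedge K^{-1}$ has energy at most $1/K$. So its energy in one of these balls is at most $1/(KJ)$. By \eqref{res}, $|h-1/K|\le J^{-1/2}\le1/(2K)$ on the corresponding ball $B(z_j,a)$. It follows that
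\[
E(x,2r)\ge V(z_j,a)/(2K)\gtrsim r^\alpha .
\]
Odd radii follow by monotonicity.
\end{proof}

The next two lemmas are standard arguments (cf.\ \cite{BCK}), given here with the losses recorded.

\begin{lemma}\label{ltail}
There is $A\lesssim1$ such that, for $1\le t\le N$ and $R>0$,
\[
\Prob_x(T_{x,R}\le t)\le\exp(1-\Phi(R,t)/A).
\]
\end{lemma}

\begin{proof}
We may assume $R\le t$. The Markov property gives
\[
E(z,r)\le u+\Prob_z(T_{z,r}>u)\max_y\Ex_yT_{z,r}.
\]
Taking $u=E(z,r)/2$ and using Lemma \ref{lexit}, we get $\Ex_z\exp(-r^{-\alpha}T_{z,r})\le e^{-c}$ for some $c\in(0,1]$ with $c\gtrsim1$. Before the walk leaves $B(x,R)$, it makes $\lfloor R/r\rfloor$ successive exits from balls of radius $r$. Therefore
\[
\Prob_x(T_{x,R}\le t)\le\exp(tr^{-\alpha}-c\lfloor R/r\rfloor).
\]
Choose $r=\lceil(2t/(cR))^{1/(\alpha-1)}\rceil$. The last inequality is trivial if $r>R$. If $r\le R$, then $r^\alpha\lesssim t$, so this radius is admissible. The exponent is at most $1-cR/(2r)$, and $R/r\gtrsim\Phi(R,t)$.
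\end{proof}

\begin{lemma}\label{ldiag}
For $1\le t\le N$ we have $p_{2t}(x,x)\approx1/t$.
\end{lemma}

\begin{proof}
Let $\theta=1-1/(2t)$ and $g=\sum_{s\ge0}\theta^sp_s(x,\cdot)$. Then $\sum_yg(y)\mu(y)=2t$, so $g(y)\le2L$ for some $y\in B(x,t^{1/\alpha})$. Also
\[
g(x)=((I-\theta P)g,g)_\mu\ge\En(g)/2 .
\]
By \eqref{res}, $(g(x)-g(y))^2\le2Kg(x)$, and hence $g(x)\lesssim1$. Since $p_{2s}(x,x)$ decreases in $s$, we have $g(x)\ge t\,p_{2t}(x,x)/4$. This proves the upper bound.

By Lemma \ref{ltail} there is $R\lesssim t^{1/\alpha}$ with $\Prob_x(X_t\in B(x,R))\ge1/2$. The Cauchy--Schwarz inequality gives $p_{2t}(x,x)\ge1/(4V(x,R))\gtrsim1/t$.
\end{proof}

In the last lemma a logarithmic Caccioppoli inequality takes the place of a Harnack chain.

\begin{lemma}\label{lhit}
Let $\tau_y$ be the hitting time of $y$. If $1\le d=d(x,y)\le t\le N$, then
\[
-\log\Prob_x(\tau_y\le t)\lesssim1+\Phi(d,t).
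\]
\end{lemma}

\begin{proof}
Let $2\le r\le t^{1/\alpha}$, $\lambda=r^{-\alpha}$ and $u(z)=\Ex_ze^{-\lambda\tau_y}$. Then $u>0$ and $Pu\le(1+2\lambda)u$. For finitely supported $\varphi$ this gives
\[
-2\lambda(\varphi,\varphi)_\mu\le\En\Big(u,\frac{\varphi^2}u\Big)
=\En(\varphi)-\sum_{\text{edges }ab}u(a)u(b)\Big(\frac{\varphi(a)}{u(a)}-\frac{\varphi(b)}{u(b)}\Big)^2 .
\]
Let $\varphi$ be the minimizer for $\rho(z,2r,4r)$. Since $(s-s')^2/(ss')\ge(\log s-\log s')^2$ for $s,s'>0$, we obtain
\[
\En_{B(z,2r)}(\log u)\le K+2\lambda V(z,4r)\lesssim1 .
\]
By \eqref{res}, $\log u$ varies by $\lesssim1$ on $B(z,r)$. Following a geodesic from $y$, where $u=1$, we get $u(x)\ge e^{-A(1+d/r)}$ with $1\le A\lesssim1$ independent of $r$.

Now put
\[
r=\min\big\{(t/(4A))^{1/\alpha},\ (t/(4Ad))^{1/(\alpha-1)}\big\}.
\]
Then $d/r\lesssim1+\Phi(d,t)$ and $\lambda t\ge2A(1+d/r)$. If $r\ge2$, it follows that
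\[
\Prob_x(\tau_y\le t)\ge u(x)-e^{-\lambda t}\ge\tfrac12e^{-A(1+d/r)} .
\]
If $r<2$, then $t\lesssim d$, so $d\lesssim\Phi(d,t)$. The degrees are at most $L$ by $(V)$, so the walk follows a given geodesic with probability at least $L^{-d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tdet}]
Lemma \ref{lnarrow} gives $\rho(x,R,2R)\gtrsim1$. The reverse bound follows from \eqref{res}, applied with radius $3R$ to the minimizer and a vertex at distance $2R$. The annulus contains $B(z,\lceil R/2\rceil)$ if $d(x,z)=\lfloor3R/2\rfloor$, so $v(x,R,2R)\approx R^\alpha$. With Lemma \ref{lexit} this proves $(ER)$. Lemma \ref{ldiag} is $(DE)$.

By Lemma \ref{ldiag} and the Cauchy--Schwarz inequality, $p_s(z,w)\lesssim1/(s+1)$ for $s\le N$. Split a walk from $x$ to $y$ at time $\lfloor t/2\rfloor$. Its position then is at distance at least $d/2$ from $x$ or from $y$. So for $d\ge1$, by reversibility,
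\[
p_t(x,y)\lesssim t^{-1}\big(\Prob_x(T_{x,d/2}\le t)+\Prob_y(T_{y,d/2}\le t)\big).
\]
Lemma \ref{ltail} now gives $(UE)$.

One of the numbers $t-\tau_y$ and $t+1-\tau_y$ is even. Hence
\[
p_t(x,y)+p_{t+1}(x,y)\ge\Prob_x(\tau_y\le t)\,p_{2t}(y,y),
\]
and $(LE)$ follows from Lemmas \ref{ldiag} and \ref{lhit}.
\end{proof}

\begin{corollary}\label{cas}
Let $(\Gamma,o)$ be random, and suppose that $(G_{R,L_R})$ fails with probability $O(1/R)$.
\begin{enumerate}
\item If $L_R$ is a power of $\log R$, then almost surely, for all large $N$, the estimates hold on $(B(o,N),N)$ with a power of $\log N$ as constant.
\item If $L_R=R^\zeta$ is admissible for every $\zeta>0$, the same holds with constant $N^\zeta$ for every $\zeta>0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply the Borel--Cantelli lemma along the powers of two. Then use Theorem \ref{tdet} with $N^2\le R<2N^2$.
\end{proof}

\section{Graphs modelled on a conformal surface}\label{smodel}

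Let $\X$ be the round sphere $\Sp$, or the plane regarded as a subset of $\Sp$. Let $D$ be a geodesic metric on $\X$ which induces the usual topology and has compact closed balls. We write $B_D$ for its open balls and $\Delta(a,\delta)$ for round discs. Gradients and integrals refer to the round metric. In this section $a\lesssim b$ means $a\le\Lambda^Cb$, where $\Lambda\ge2$ and $C=C(\alpha)$.

\begin{definition}\label{dmodel}
We say that $\Gamma$ is \emph{$\Lambda$-modelled on $\X$ at $x$ up to radius $R$} if there is a map $\pi:\Gamma\to\X$ with the following properties, where $U=B_D(\pi x,R)$ and $W=\pi^{-1}(U)$.
\begin{itemize}
\item[$(M1)$] For $y,z\in W$ the ratio $(D(\pi y,\pi z)+1)/(d(y,z)+1)$ lies in $[\Lambda^{-1},\Lambda]$. Moreover $B(x,R/\Lambda)\subset W$, and every point of $U$ is within distance $\Lambda$ of $\pi(\Gamma)$.
\item[$(M2)$] $\Lambda^{-1}r^\alpha\le V(y,r)\le\Lambda r^\alpha$ for $y\in W$ and $1\le r\le R$.
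\item[$(M3)$] For $a\in U$ and $1\le r\le R$ there is a smooth $\psi:\Sp\to[0,1]$, equal to $1$ on $B_D(a,r)$ and supported in $B_D(a,3r)$, with $\int|\nabla\psi|^2\le\Lambda$.
\item[$(M4)$] $\Delta(a,e^{-\Lambda})\subset B_D(a,1)$ for $a\in U$.
\end{itemize}
\end{definition}

\begin{theorem}\label{tmodel}
In this situation $(x,r)$ is $\Lambda^{C_1}$-good for $1\le r\le R/\Lambda^{C_1}$, where $C_1=C_1(\alpha)$.
\end{theorem}

The proof uses only points within distance $\lesssim r$ of $x$ or $\pi x$, and radii $\lesssim r$, so $(M1)$--$(M4)$ always apply. Let $\delta=e^{-\Lambda}/5$, and let $u_a$ be the mean of a function $u$ over $\Delta(a,\delta)$. Planarity enters through the following length-area estimate.

\begin{lemma}\label{lplanar}
Let $r\ge1$, $D(a,b)<r$ and $O=B_D(a,3r)$. If $u$ is smooth near the closure of $O$, then
\[
(u_a-u_b)^2\lesssim\int_O|\nabla u|^2 .
\]
\end{lemma}

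\begin{proof}
Write $|a-b|$ for the round distance. If $|a-b|\le4\delta$, use the Poincar\'e inequality in $\Delta(a,5\delta)\subset O$.

Otherwise we may assume that $u=u_a$ on $\Delta(a,\delta)$ and $u=u_b$ on $\Delta(b,\delta)$. To arrange this, subtract $\chi\cdot(u-u_a)$, where $\chi$ is a standard bump function supported in $\Delta(a,2\delta)$, and do the same at $b$. By the Poincar\'e inequality this increases the energy by at most a constant factor. We may also assume that $u_a<u_b$ and that $u$ is smooth on $\Sp$.

Let $\psi$ be given by $(M3)$ for $(a,r)$, and put
\[
\omega(z)=\frac1{\max\{\delta,\ \min(|z-a|,|z-b|)\}} .
\]
Then $\int\omega^2\le C\log(1/\delta)\lesssim1$. If $c\in(u_a,u_b)$ is a regular value, then $\{u=c\}$ is a finite union of disjoint smooth Jordan curves. One of them, $J$, separates $a$ from $b$. We claim that
\begin{equation}\label{length}
\int_{J\cap O}(\omega+|\nabla\psi|)\,ds\ge1 .
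\end{equation}

The curve $J$ meets a $D$-geodesic from $a$ to $b$, and $\psi=1$ there. So if $J$ leaves $O$, the term $|\nabla\psi|$ gives \eqref{length}. Suppose that $J\subset O$. Take $z\in J$ and let $s=\min(|z-a|,|z-b|)\ge\delta$. The complement of $\Delta(z,s)$ is connected and contains $a$ and $b$, so $J$ must meet it. Thus $J$ has length at least $2s$ inside $\Delta(z,s)$, where $\omega\ge1/(2s)$. This proves \eqref{length}.

By Sard's theorem and the coarea formula, $u_b-u_a\le\int_O(\omega+|\nabla\psi|)|\nabla u|$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tmodel}]
Condition $(V)$ is $(M2)$. For the other two we pass between $\Gamma$ and $\X$ as in \cite{Ka}. Let $r'=\Lambda(r+1)$.

Take $\psi$ from $(M3)$ for $(\pi x,r')$. Put $f(y)=\psi_{\pi y}$ on $W$, and $f=0$ elsewhere. By $(M1)$ and $(M4)$, $f=1$ on $B(x,r)$, and $f$ vanishes outside a ball of radius $\lesssim r$. For an edge $yz$ on which $f$ varies, Lemma \ref{lplanar} gives
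\[
(f(y)-f(z))^2\lesssim\int_{B_D(\pi y,6\Lambda)}|\nabla\psi|^2 .
\]
By $(M1)$ and $(M2)$, a point of $\X$ lies in the balls of $\lesssim1$ edges. Hence $\En(f)\lesssim1$, which proves $(\rho_\ge)$.

Next let $f$ be any function on $\Gamma$. Let $Y$ be the set of vertices $z$ for which $B_D(\pi z,2\Lambda)$ meets $O'=B_D(\pi x,4r')$. These balls cover $O'$. Take $\psi^z$ from $(M3)$ for $(\pi z,2\Lambda)$, and define on $O'$
\[
\chi^z=\psi^z\Big/\sum_{w\in Y}\psi^w,\qquad F=\sum_{z\in Y}f(z)\chi^z .
\]
The denominator is at least $1$, and each support meets $\lesssim1$ others. So $\int_{O'}|\nabla\chi^z|^2\lesssim1$.

On $O'\cap B_D(\pi z,2\Lambda)$ we have $F-f(z)=\sum_w(f(w)-f(z))\chi^w$. Only $\lesssim1$ vertices $w$ contribute, and they lie in $B(z,M)$ for some $M\lesssim1$. Therefore both $\sup(F-f(z))^2$ and $\int|\nabla F|^2$, taken over this set, are $\lesssim\En_{B(z,M)}(f)$. Let $y\in B(x,r)$. Apply Lemma \ref{lplanar} to $F$ with $a=\pi x$, $b=\pi y$ and radius $r'$. We get
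\[
(f(x)-f(y))^2\lesssim\sum_{z\in Y}\En_{B(z,M)}(f).
\]
Each edge is counted $\lesssim1$ times and lies within distance $\lesssim r$ of $x$. This proves $(\rho_\le)$.
\end{proof}

We shall check $(M1)$ with the help of a counting argument.

\begin{lemma}\label{lcells}
Let $q$ be a continuous map from $\mathbb R$, or from a circle of integer length, onto a metric space. Suppose that the image $m$ of Lebesgue measure is finite on balls. Call the sets $q([k,k+1])$, $k\in\mathbb Z$, \emph{cells}. Let $A\subset B(a,r)$ be connected, and let the cells that meet $A$ have diameter at most $K$. Then there are at most $m(B(a,r+K))$ such cells. Any two of them are joined by a chain of such cells in which consecutive ones intersect.
\end{lemma}

\begin{proof}
The corresponding unit intervals lie in $q^{-1}(B(a,r+K))$. A finite closed cover of a connected set, all of whose members meet that set, has a connected intersection graph.
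\end{proof}

\section{Uniform quadrangulations}\label{squad}

In this section $\alpha=4$, and $a\lesssim b$ means $a\le(\log n)^Cb$ with an absolute constant $C$. The main results are the following two theorems.

\begin{theorem}\label{tquad}
There is a constant $\kappa$ such that the following holds.
\begin{enumerate}
\item Let $\Gamma$ be $Q_n$ or $M_n$, and let $L=(\log n)^\kappa$. With high probability, $(ER)$, $(DE)$, $(UE)$ and $(LE)$ hold on $(\Gamma,n/L)$ with constant $L$.
\item Let $\Gamma$ be the UIPQ. Almost surely, for all large $N$, they hold on $(B(o,N),N)$ with constant $(\log N)^\kappa$.
\end{enumerate}
\end{theorem}

Let $(\X_n,D,m)$ be the Brownian sphere, with distances multiplied by $(8n/9)^{1/4}$ and with total mass $2n$. Let $q$ be its standard parametrization by the circle $\mathbb T=\mathbb R/2n\mathbb Z$, and write $D(s,t)=D(q(s),q(t))$.

\begin{theorem}\label{tcouple}
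There are a coupling of $Q_n$ with $\X_n$ and an enumeration $e_0,\dots,e_{2n-1}$ of the edges of $Q_n$ such that, with high probability,
\[
d(e_{\lfloor s\rfloor},e_{\lfloor t\rfloor})+1\approx D(s,t)+1\qquad\text{for all }s,t\in\mathbb T .
\]
\end{theorem}

\subsection{Labelled trees and the Brownian sphere}

For a continuous function $f$ on $\mathbb T$ put
\[
d_f(s,t)=f(s)+f(t)-2\max\Big(\min_{[s,t]}f,\ \min_{[t,s]}f\Big),
\]
where $[s,t]$ and $[t,s]$ are the two arcs. This is a pseudometric whose quotient is a real tree, and $|d_f-d_g|\le4\|f-g\|_\infty$. Sequences are extended to $\mathbb T$ by linear interpolation.

Let $S$ be a simple random walk bridge with $2n$ steps. The quotient by $d_S$ is a plane tree $\mathsf T$ with $n$ edges, one for each up-step of $S$. Its corners are the integers $i\in\mathbb T$, and we write $c_i$ for the vertex at corner $i$. Rooted at corner $0$, the tree is uniform. Indeed, each rooted tree comes from $n+1$ bridges, one for each choice of the vertex where $S$ is smallest.

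Give the vertices labels $\ell$, with $\ell(c_0)=0$ and with independent increments along the edges, uniform on $\{-1,0,1\}$. Write $\ell_i=\ell(c_i)$. Draw an edge $e_i$ from corner $i$ to its \emph{successor}, the next corner with label $\ell_i-1$. If there is none, draw $e_i$ to an extra vertex $\partial$. By the Cori--Vauquelin--Schaeffer bijection \cite{CS}, these edges form a graph with the law of $Q_n$. In this graph
\begin{equation}\label{upperd}
d(c_i,c_j)\le d_\ell(i,j)+2,\qquad d(c_i,c_j)\le3\,d_S(i,j).
\end{equation}
The first bound is \cite[Lemma 3.1]{LG1}. It implies the second, because the ends of a tree edge sit at consecutive corners.

Let $b$ be a Brownian bridge of duration $2n$. By Vervaat's theorem \cite{Ve}, the quotient $\mathcal T$ by $d_b$ is a Brownian tree. Given $b$, let $Z$ be the continuous centred Gaussian process with $Z_0=0$ and $\operatorname{Var}(Z_s-Z_t)=\frac23d_b(s,t)$. Then $D$ is the largest pseudometric on $\mathbb T$ that is at most $d_Z$ and vanishes where $d_b$ does, and $\X_n$ is its quotient. We use the following known facts.

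\begin{itemize}
\item[(B1)] $\X_n$ is a compact geodesic space. If $D(s,t)=0$, then there are $s',t'$ with $d_b(s,s')=d_Z(s',t')=d_b(t',t)=0$ (\cite[Theorem 3.4]{LG1}, \cite{LG2}, \cite{Mi}).
\item[(B2)] In the Brownian tree of unit mass, almost surely, all balls of sufficiently small radius $r$ have mass at most $Cr^2\log(1/r)$ \cite{Cr2}.
\item[(B3)] Up to constant factors, the Brownian sphere is the $\sqrt{8/3}$-LQG sphere as a metric measure space. This identifies it with $\Sp$, and the identity map from the round metric to $D$ is almost surely a H\"older continuous homeomorphism \cite{MS}.
\item[(B4)] There is $\kappa_0$ such that the following holds almost surely on the sphere of unit mass, for all sufficiently small $r$ and all $a$. The mass of $B_D(a,r)$, and the mean exit time from it of Liouville Brownian motion started at $a$, both lie between $r^4(\log\frac1r)^{-\kappa_0}$ and $r^4(\log\frac1r)^{\kappa_0}$ \cite[Sections 1.3, 4 and 6]{AKKM}.
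\end{itemize}

We rescale these facts. With high probability, balls of radius $\lesssim1$ in $\mathcal T$ have mass $\lesssim1$. With high probability, the masses and exit times of (B4) in $\X_n$ are $\approx r^4$ for all $a$ and all $1/2\le r\le n^{1/4}/\log n$.

\subsection{The coupling}

\begin{lemma}\label{lsnake}
There is a coupling of $(S,\ell)$ with $(b,Z)$ such that, with high probability,
\[
\|S-b\|_\infty\le C\log n,\qquad\|\ell-Z\|_\infty\le C(\log n)^2,
\]
and $b$ and $Z$ oscillate by at most $C\log n$ on each unit interval.
\end{lemma}

\begin{proof}
Couple $S$ and $b$ by the Koml\'os--Major--Tusn\'ady theorem for bridges \cite[Theorem 4.1]{Ch}. With high probability the first bound holds, and
\[
|b_s-b_t|\le C(\log n)^{1/2}|s-t|^{1/3}\qquad\text{for }|s-t|\le1 .
\]
Condition on such a pair $(S,b)$. Then $|d_S-d_b|\le K:=C\log n$. For each vertex $c$ of $\mathsf T$ choose one of its corners, and let $c'$ be the image of that corner in $\mathcal T$. For $c_0$ choose corner $0$. The map $c\mapsto c'$ changes distances by at most $K$.

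\emph{Step 1: decomposing the two trees.} We use the heavy paths of \cite{ST}. Root $\mathsf T$ at $y_0=c_0$. At each vertex that has children, select the edge to a child with the most descendants. Let $P_1$ run from $y_0$ along selected edges to a leaf. Each unselected edge starts a further path, which continues along selected edges to a leaf. These paths partition the edges. Number them so that each $P_j$ with $j>1$ starts on an earlier path. Let $y_j$ be the leaf of $P_j$ and $l_j$ its length. Passing down an unselected edge at least halves the size of the subtree. So every vertex is reached from $y_0$ through at most $1+\log_2(n+1)$ paths.

In $\mathcal T$, let $P'_j$ be the segment from $y'_j$ to the subtree spanned by $y'_0,\dots,y'_{j-1}$, and let $l'_j$ be its length. In a tree, the distance from $z$ to the segment $[x,y]$ is
\begin{equation}\label{gromov}
\tfrac12\big(\operatorname{dist}(z,x)+\operatorname{dist}(z,y)-\operatorname{dist}(x,y)\big).
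\end{equation}
Now $l_j$ is the least distance from $y_j$ to a segment $[y_0,y_i]$ with $i<j$, and similarly for $l'_j$. Hence $|l_j-l'_j|\le3K/2$.

Let $c$ be a vertex of $P_j$ at distance $u$ from $y_j$. Let $c''$ be the point of $P'_j$ at distance $u\wedge l'_j$ from $y'_j$. By \eqref{gromov}, $c'$ is within $3K/2$ of $[y'_0,y'_j]$. Also by \eqref{gromov}, the distance from $y'_j$ to the projection of $c'$ on that segment differs from $u$ by at most $3K/2$. Therefore $\operatorname{dist}(c',c'')\le5K$.

\emph{Step 2: constructing the labels.} Take independent pairs $(\xi^j,\beta^j)$. Here $\xi^j$ is a walk with steps uniform on $\{-1,0,1\}$, and $\beta^j$ is a Brownian motion of variance $2/3$. By \cite{KMT} they can be coupled so that $\max_{u\le n}|\xi^j_u-\beta^j_u|\le C\log n$ with probability at least $1-n^{-2}$.

Define $\ell$ and $Z$ by $\ell(y_0)=Z(y'_0)=0$ and by the following rule. The increments of $\ell$ along $P_j$, read from $y_j$, are those of $\xi^j$. The increments of $Z$ along $P'_j$, read from $y'_j$, are those of $\beta^j$. Extend $Z$ to the rest of $\mathcal T$ by its conditional law. Given $(S,b)$, both $\ell$ and $Z$ have the required laws.

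\emph{Step 3: the error.} Let $\varepsilon(c)=\ell(c)-Z(c')$. For $c\in P_j$ as in Step 1,
\[
\varepsilon(c)-\varepsilon(y_j)=(\xi^j_u-\beta^j_u)+(\beta^j_u-\beta^j_{u\wedge l'_j})+(Z(c'')-Z(c')).
\]
The last two terms are centred Gaussian variables of variance at most $5K$. There are at most $2n$ pairs $(c,j)$. So with high probability $\varepsilon$ oscillates by at most $C\log n$ on every $P_j$. As $\varepsilon(y_0)=0$, Step 1 gives $|\varepsilon|\le C(\log n)^2$.

Each variable $Z_i-Z(c'_i)$ has variance at most $K$, so with high probability all of them are $O(\log n)$. Finally, $\operatorname{Var}(Z_s-Z_t)\le C(\log n)^{1/2}|s-t|^{1/3}$ on a unit interval. By Dudley's entropy bound and Gaussian concentration, the oscillation of $Z$ there exceeds $C\log n$ with probability at most $n^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tcouple}]
By Lemma \ref{lsnake} we may assume that $|d_S-d_b|\lesssim1$ and $|d_\ell-d_Z|\lesssim1$. We may also assume that unit intervals have diameter $\lesssim1$ for both $d_b$ and $D$. Put $c_s=c_{\lfloor s\rfloor}$, which is an end of $e_{\lfloor s\rfloor}$.

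Suppose first that $c_i=c_j$. Then $d_b(i,j)\lesssim1$. Apply Lemma \ref{lcells} and (B2) to the segment between $i$ and $j$ in $\mathcal T$. It gives a chain of $\lesssim1$ unit intervals in which consecutive ones contain times at $d_b$-distance zero. Hence $D(i,j)\lesssim1$.

If $j$ is the successor of $i$, then $d_\ell(i,j)=1$. If $i$ and $j$ are both joined to $\partial$, then $d_\ell(i,j)=0$. In either case $D(i,j)\le d_Z(i,j)\lesssim1$. Following a geodesic of $Q_n$ we obtain $D(s,t)\lesssim d(c_s,c_t)+1$.

For the converse, if $D(s,t)=0$ then (B1) and \eqref{upperd} give $d(c_s,c_t)\lesssim1$. If $D(s,t)\le1$, apply Lemma \ref{lcells} and (B4) to a $D$-geodesic. It gives a chain of $\lesssim1$ cells in which consecutive ones intersect, and again $d(c_s,c_t)\lesssim1$. In general, cut a $D$-geodesic into pieces of length at most one.
\end{proof}

\subsection{Finite maps}

\begin{proposition}\label{pfinite}
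There is $\kappa_1$ such that, with $L=(\log n)^{\kappa_1}$ and with high probability, every pair $(x,r)$ with $1\le r\le n^{1/4}/L$ is $L$-good in $Q_n$. The same holds in $M_n$.
\end{proposition}

\begin{proof}
We apply Theorem \ref{tmodel} with $R=n^{1/4}/(\log n)^C$, for a large $C$, and with $\Lambda\lesssim1$. Let $\pi x=q(i)$, where $e_i$ is an edge at $x$. Theorem \ref{tcouple} gives $(M1)$. Up to a factor two, $V(x,r)$ is the Lebesgue measure of $\{s:d(x,e_{\lfloor s\rfloor})<r\}$. So $(M2)$ follows from Theorem \ref{tcouple} and (B4). Fact (B3) gives $(M4)$.

For $(M3)$, let $u(z)$ be the mean exit time of Liouville Brownian motion from $O=B_D(a,2r)$, started at $z$. Comparing $O$ with balls centred at $z$, we get $u\lesssim r^4$ on $O$ and $u\gtrsim r^4$ on $B_D(a,3r/2)$. The process is the time change of Brownian motion by $m$, so $u$ is the Green potential of $m$ in $O$. Thus $u\in W^{1,2}_0(O)$ and
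\[
\int|\nabla u|^2=C\int_Ou\,dm\lesssim r^8 .
\]
Divide $u$ by its infimum over $B_D(a,3r/2)$ and truncate it at $1$. Then mollify it at a sufficiently small round scale. This gives $\psi$.

By Tutte's bijection, $Q_n$ is the incidence graph of the vertices and faces of $M_n$, with one edge for each corner of $M_n$. A vertex or face of $M_n$ has the same degree in $Q_n$, and these degrees are $\lesssim1$ by $(M2)$. So the two graph distances are $\approx$ each other on the vertices of $M_n$, and every edge of $Q_n$ has exactly one end among these vertices. Hence the restriction of $\pi$ satisfies $(M1)$ and $(M2)$ for $M_n$.
\end{proof}

The first part of Theorem \ref{tquad} follows from this proposition and Theorem \ref{tdet}.

\subsection{The infinite quadrangulation}

Proposition \ref{pfinite} gives no rate of convergence. Independence supplies one: a bad local pattern that was not very rare would occur somewhere in $Q_n$.

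\begin{proposition}\label{pinfinite}
In the UIPQ, $(G_{R,L_R})$ fails with probability $O(1/R)$, where $L_R$ is a power of $\log R$.
\end{proposition}

\begin{proof}
Let $R$ be a large integer. Put $H=R^2$, $M=H^{10}$, $n=M^3$ and $L=(\log n)^{\kappa_1}$.

Consider a finite labelled plane tree $\mathbf t$ whose root is attached by one edge to a larger labelled tree. Shift the labels so that the root of $\mathbf t$ has label $0$. The contour of $\mathbf t$ begins and ends with label $0$, and labels change by at most one at each step. So the successor of a corner of $\mathbf t$ with positive label is a later corner of $\mathbf t$. For the same reason, such a corner can only be the successor of earlier corners of $\mathbf t$. Thus $\mathbf t$ determines all the edges of the map at its vertices of positive label.

Labels change by one along the edges of the map. So if $w\in\mathbf t$ has label $H$, then $\mathbf t$ determines whether $(G_{R,L})$ holds with $w$ as root. Call $\mathbf t$ \emph{bad} if the condition fails for some such $w$. A given $\mathbf t$ with $k$ edges, together with its attaching edge, is coded by $2k+2$ steps of a simple random walk and $k$ label increments. This code has probability $12^{-k}/4$. Let $\beta$ be the sum of these probabilities over the bad trees with $k\le M$.

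Cut a walk of $2n$ steps, with label increments on its up-steps, into blocks of length $2M+2$. Independently, each block begins with the code of a bad tree with probability $\beta$. Conditioning the walk to be a bridge multiplies probabilities by at most $2n+1$. If some block of the bridge begins in this way, the event of Proposition \ref{pfinite} fails. So for large $R$,
\[
\tfrac12\le(2n+1)(1-\beta)^{\lfloor n/(M+1)\rfloor},
\]
and hence $\beta\le CM(\log n)/n$.

By \cite{CMM}, the UIPQ is obtained by the successor rule from the labelled tree coded by a two-sided simple random walk. Its root is $c_0$ or a neighbour of $c_0$, so we may take $c_0$ as the root. The tree has one infinite ray $u_0=c_0,u_1,\dots$. Let $h$ be the first index with $\ell(u_h)=\ell(c_0)-H$. Let $\mathbf t$ be the finite tree, rooted at $u_h$, that is cut off by the edge $u_hu_{h+1}$. It is coded by the walk between its visits to $-h-1$ nearest to time $0$ on either side.

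Standard hitting time bounds give $\Prob(h>H^4)\le C/H$. They also show that $\mathbf t$ has more than $M$ edges with probability at most $C/H$. A given tree with $k$ edges, with time $0$ at a given one of its $2k+1$ contour positions, occurs as $\mathbf t$ with probability at most $12^{-k}/4$. If $(G_{R,L})$ fails, then $\mathbf t$ is bad. So the failure probability is at most $C/H+(2M+1)\beta=O(1/R)$.
\end{proof}

Corollary \ref{cas} now gives the second part of Theorem \ref{tquad}.

\begin{remark}
On the UIPQ, Lemmas \ref{lexit} and \ref{ltail}, the Markov property and the Borel--Cantelli lemma show that $\max_{s\le t}d(o,X_s)$ is almost surely $t^{1/4}$ up to a power of $\log t$, for all large $t$. This is the form conjectured in \cite[Conjecture 1]{BC}.
\end{remark}

\section{The other universality classes}\label{sgamma}

\begin{theorem}\label{tgamma}
Let $\Gamma$ be a mated-CRT map with parameter $\gamma\in(0,2)$, or one of the four maps of \cite{GHS} listed in Section \ref{smaps}. Let $\alpha=d_\gamma$ and $\zeta>0$. Almost surely, for all large $N$, $(ER)$, $(DE)$, $(UE)$ and $(LE)$ hold on $(B(o,N),N)$ with constant $N^\zeta$.
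\end{theorem}

Let $Y=(Y^1,Y^2)$ be a two-sided Brownian motion with correlation $-\cos(\pi\gamma^2/4)$. Call two times $s\le t$ \emph{linked} if $Y^k_s=Y^k_t=\min_{[s,t]}Y^k$ for $k=1$ or $k=2$. The mated-CRT map $\mathcal G$ has vertex set $\mathbb Z$ and root $0$. Distinct vertices $i,j$ are adjacent if $[i,i+1]$ and $[j,j+1]$ contain linked times. The edge is doubled if this happens for both values of $k$ and $|i-j|>1$.

By the mating-of-trees theorem \cite{DMS}, $Y$ encodes a $\gamma$-quantum cone on $\mathbb C$, with LQG measure $m$, and a space-filling SLE curve $\eta$ from $\infty$ to $\infty$ parametrized by $m$. We have $\eta(s)=\eta(t)$ exactly when $s$ and $t$ are joined by a finite chain of linked times. The curve visits the origin only at time $0$.

Let $D$ be the LQG metric. It is geodesic, induces the usual topology and has compact closed balls (\cite{DFGPS}, \cite{GM2}). Almost surely, for each compact $K\subset\mathbb C\setminus\{0\}$ and each $\epsilon>0$, there is $C$ such that the following holds.
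\begin{itemize}
\item[(L1)] $C^{-1}r^{\alpha+\epsilon}\le m(B_D(a,r))\le Cr^{\alpha-\epsilon}$ for $a\in K$ and $r\le1/C$ \cite[Theorem 1.1]{AFS}.
\item[(L2)] $D(a,b)\le C|a-b|^\theta$ on $K$, where $\theta=\theta(\gamma)>0$ \cite[Theorem 1.7]{DFGPS}.
\item[(L3)] If $I$ is an interval and $\eta(I)\subset K$, then $\eta(I)$ has $D$-diameter at most $C|I|^{1/\alpha-\epsilon}$ \cite{GS}.
\item[(L4)] If $\eta(I)\subset K$ has Euclidean diameter $s$, then its area is at least $s^{2+\epsilon}/C$ \cite[Proposition 3.4]{GHM}.
\end{itemize}
It makes no difference whether these facts are stated for the cone or for the whole-plane free field. Away from the origin the two fields can be coupled to differ by a continuous function, and this only changes $C$.

\begin{proposition}\label{pcrt}
Let $\zeta>0$. With high probability, $(x,r)$ is $n^\zeta$-good in $\mathcal G$ whenever $d(x,[n,2n])\le n^{1/(8\alpha)}$ and $1\le r\le n^{1/(8\alpha)}$.
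\end{proposition}

\begin{proof}
Fix a compact neighbourhood $K$ of $\eta([1,2])$ that avoids the origin. Multiply time and $m$ by $n$, and $D$ by $n^{1/\alpha}$. By Brownian scaling, the graph defined by the new unit intervals has the law of $\mathcal G$. In this proof $a\lesssim b$ means $a\le n^{o(1)}b$, almost surely and uniformly.

We work within $D$-distance $n^{1/(2\alpha)}$ of $\eta([n,2n])$. For large $n$ this region, and all the cells that meet it, lie in $K$. There the cells have $D$-diameter $\lesssim1$ by (L3). By (L1), $m(B_D(a,r))\approx r^\alpha$ for $1\le r\le n^{1/(2\alpha)}$. We check $(M1)$--$(M4)$ with $\pi(i)=\eta(i)$, $R=n^{1/(4\alpha)}$ and $\Lambda=n^{o(1)}$. Theorem \ref{tmodel} then finishes the proof.

The cells of adjacent vertices intersect, so $D$ grows by $\lesssim1$ along an edge. By Lemma \ref{lcells}, only $\lesssim1$ cells meet a given cell, so the degrees are $\lesssim1$. Two cells with a common point are joined in $\mathcal G$ through cells containing that point, and hence are at graph distance $\lesssim1$. Applying Lemma \ref{lcells} to the unit pieces of a $D$-geodesic, we get $d\lesssim D+1$. This proves $(M1)$. Each cell has unit mass, so $(M2)$ follows. Fact (L2) gives $(M4)$.

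It remains to prove $(M3)$ for $(a,r)$. Discs are Euclidean in the rest of the proof, which is allowed because the Dirichlet integral is conformally invariant. For $w\in B_D(a,r)$, let $s=s(w)$ be the largest power of two with $\Delta(w,2s)\subset B_D(w,r)$. By (L2), $s\ge n^{-C}$. Also $s\to0$ uniformly, because the $D$-balls shrink to points. We claim that
\begin{equation}\label{charge}
m\big(\Delta(w,6s)\cap B_D(a,3r)\big)\gtrsim r^\alpha .
\end{equation}

By the choice of $s$, there is a straight segment in $\Delta(w,4s)$ from $w$ to a first point at $D$-distance $r$ from $w$. Consider the excursions of $\eta$ into $\Delta(w,5s)$ that meet this segment. Each has Euclidean diameter at least $s$, and their overlaps have zero area. By (L4) there are $\lesssim1$ of them. They cover the segment, so one of them has $D$-diameter $\gtrsim r$. Shortening it if necessary, we get a piece of $\eta$ of $D$-diameter $\gtrsim r$ inside $B_D(w,2r)$. By (L3) its mass is $\gtrsim r^\alpha$. This proves \eqref{charge}.

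For each of the $O(\log n)$ values of $s$, choose a maximal $s$-separated subset of $\{w:s(w)=s\}$. For fixed $s$ the discs $\Delta(w,6s)$ about the chosen points have bounded overlap. By \eqref{charge} and (L1), there are therefore $\lesssim1$ chosen points in all. The discs $\Delta(w,s(w))$ about them cover $B_D(a,r)$. Let $\chi_w$ be a bump function of bounded energy, equal to $1$ on $\Delta(w,s(w))$ and supported in $\Delta(w,2s(w))$. Then $\psi=1-\prod_w(1-\chi_w)$ satisfies $(M3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tgamma}]
By Corollary \ref{cas} it suffices to show, for each small $\zeta>0$, that $(G_{R,R^\zeta})$ fails with probability $O(1/R)$.

First let $\Gamma=\mathcal G$ and $H=R^2$. By \cite[Lemma 1.11]{GHS} there is an integer $A\ge2\alpha$ such that, with $M=H^A$, we have $B(0,H+1)\subset[-M,M]$ with probability $1-O(1/R)$. Let $F$ be the event that this inclusion holds and $(G_{R,R^\zeta})$ fails.

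Almost surely, a vertex $i\le M$ has a neighbour larger than $M$ exactly when $\min_{[i,i+1]}Y^k\le\min_{[i+1,M+1]}Y^k$ for some $k$. The analogous statement holds on the left. So $F$ depends only on the increments of $Y$ on $[-M,M+1]$. Take $n=M^2$, so that $R\le n^{1/(8\alpha)}$. There are $\lfloor n/(2M+1)\rfloor$ independent translates of $F$ centred in $[n,2n]$. By Proposition \ref{pcrt}, with high probability none of them occurs. Hence $\Prob(F)\le CM/n=O(1/R)$, which settles this case.

For the other four maps we use the coupling of \cite[Theorem 2.1 and Lemma 1.11]{GHS}; see also \cite[Section 4]{GM1}. Let $K=(\log R)^C$. With probability $1-O(1/R)$ there are finite rooted graphs $\Gamma'$ and $\mathcal G'$ that agree with $\Gamma$ and $\mathcal G$ up to distance $R^2$ from the roots, and root-preserving maps $\sigma:\Gamma'\to\mathcal G'$ and $\sigma':\mathcal G'\to\Gamma'$, with the following properties.
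\begin{itemize}
\item Each edge $xy$ is assigned a path from $\sigma x$ to $\sigma y$ of length at most $K$, and each vertex lies on at most $K$ of these paths. The same holds for $\sigma'$.
\item The maps $\sigma\sigma'$ and $\sigma'\sigma$ move vertices by at most $K$.
\end{itemize}
By the first case we may assume that $\mathcal G$ satisfies $(G_{R^2,R^\zeta})$. Let $x\in B(o,R)$ and $1\le r\le R$. Counting paths gives
\[
V_\Gamma(x,r)\le2K\,V_{\mathcal G}(\sigma x,Kr),\qquad V_{\mathcal G}(\sigma x,r)\le2K\,V_\Gamma(x,Kr+K),
\]
and $(V)$ follows. By the Cauchy--Schwarz inequality, the energy of $f\circ\sigma$ in a set is at most $K^2$ times the energy of $f$ in the $K$-neighbourhood of the image of that set. The same holds for $\sigma'$. Composing the minimizer for $(\sigma x,Kr)$ with $\sigma$ gives $(\rho_\ge)$. For $(\rho_\le)$, apply the same condition in $\mathcal G$ to $f\circ\sigma'$ between $\sigma x$ and $\sigma y$. Then join $x$ to $\sigma'\sigma x$, and $y$ to $\sigma'\sigma y$, by paths of length at most $K$.

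Thus $(x,r)$ is $K^CR^\zeta$-good in $\Gamma$. Since $\zeta$ is arbitrary, the proof is complete.
\end{proof}

\begin{remark}
Some error factor is necessary, because the degrees are unbounded. We do not know whether $N^\zeta$ in Theorem \ref{tgamma} can be replaced by a power of $\log N$. Note also that $(UE)$ and $(LE)$ match in the exponent, up to the error factor. We do not claim a lower bound of order $1/(Lt)$ near the diagonal when $x\ne y$.
\end{remark}

\section{List of lettered conditions}

\begin{center}
\begin{tabular}{lll}
abbreviation & refers to & meaning\\[2pt]
$(V)$ & Definition \ref{dgood} & volume growth\\
$(\rho_\ge)$ & Definition \ref{dgood} & lower bound for the resistance of an annulus\\
$(\rho_\le)$ & Definition \ref{dgood} & upper bound for the resistance inside a ball\\
$(G_{R,L})$ & Definition \ref{dgood} & all pairs near the root are good\\
$(ER)$ & Definition \ref{dest} & Einstein relation\\
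$(DE)$ & Definition \ref{dest} & diagonal heat kernel estimate\\
$(UE)$, $(LE)$ & Definition \ref{dest} & sub-Gaussian upper and lower estimates\\
$(M1)$--$(M4)$ & Definition \ref{dmodel} & comparison with a conformal surface
\end{tabular}
\end{center}

\end{document}
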